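\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rC}{\mathrm{C}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
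\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Derivative cocycles, strong ergodicity and full factors]{Derivative cocycles, strongly ergodic actions and full group measure space factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for strong ergodicity and for fullness that involves only the derivative of an action. Let a countable group act ergodically by $\rC^1$ diffeomorphisms on a manifold endowed with its Lebesgue measure class. If the projectivized cotangent bundle carries no invariant field of probability measures, then the action is strongly ergodic. If the same holds for the tangent bundle as well, then the factor of the orbit equivalence relation is full. The group is arbitrary and no measure has to be preserved. It follows that every countable dense subgroup of $\PSL_n(\R)$, $n \geq 3$, whether or not its entries are algebraic, gives full group measure space factors of type ${\rm II}_\infty$ and of type ${\rm III}_\lambda$ for all $0 < \lambda \leq 1$. We also show that every closed connected manifold of dimension at least two carries a $\rC^1$-open set of finitely generated actions that are strongly ergodic and have full type ${\rm III}$ factors, and that mapping class groups act strongly ergodically on $\SU(2)$-character varieties.
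\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

An ergodic nonsingular action $\Gamma \curvearrowright (X, \mu)$ of a countable group has an orbit equivalence relation $\cR$ and an associated factor $\rL(\cR)$ \cite{FM77}. When the action is essentially free, this is the {\em group measure space factor} $\rL^\infty(X) \rtimes \Gamma$ of Murray and von Neumann. The factor is {\em full} if its central sequences are all trivial \cite{Co74}. Fullness can fail in two ways. There may be nontrivial central sequences inside $\rL^\infty(X)$, which is to say that the action is not {\em strongly ergodic}. There may also be central sequences that stay away from $\rL^\infty(X)$, as in the example of Connes and Jones \cite{CJ82}.

Houdayer and Isono \cite{HI16} asked for conditions on the group and on the action that ensure fullness, especially in type ${\rm III}$. For free probability measure preserving actions, Choda \cite{Ch82} had excluded the second kind of central sequence whenever $\Gamma$ is not inner amenable. Houdayer and Isono proved that every strongly ergodic free nonsingular action of a bi-exact group gives a full factor. Ozawa \cite{Oz16} extended this to further groups, among them $\SL_3(\Z)$, and also treated lattices of simple Lie groups acting on homogeneous spaces with nonamenable stabilizers. Each of these results rests on a property of the acting group. Strong ergodicity has to be established separately. In \cite{HI16} it comes from the local spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy \cite{BISG17}, which concerns dense subgroups of simple Lie groups with {\em algebraic} entries.

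In this paper we show that, for differentiable actions of arbitrary groups, the derivative controls both kinds of central sequence. An almost invariant function oscillates, and its directions of oscillation are covectors. A central sequence outside $\rL^\infty(X)$ moves points to nearby points, and its directions of displacement are tangent vectors. In both cases the distribution of these directions is invariant under the derivative.

Let $X$ be a manifold and $\mu$ a probability measure on $X$ with a smooth positive density. We say that a countable Borel equivalence relation $\cR$ on $X$ is {\em of class} $\rC^1$ if it is a countable union of graphs of Borel maps, each of which is the restriction of a $\rC^1$ diffeomorphism between open subsets of $X$. Examples are orbit equivalence relations of $\rC^1$ actions, holonomy relations of $\rC^1$ foliations, and all their Borel subrelations. Such a relation acts on the bundles $TX$ and $T^*X$ through its derivative cocycle. Let $E$ be one of these bundles and $B \subset X$ an $\cR$-invariant Borel set. An {\em invariant field on $E$ over $B$} is a measurable family $(m_x)_{x \in B}$ of finite positive measures on the projective spaces $\bP(E_x)$ that is invariant under this action and is not almost everywhere zero. We omit ``over $B$'' when $B = X$.

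Our first main result is the following. Ultraproduct notation is recalled in Section \ref{preliminaries}.

\begin{letterthm}\label{thmA}
Let $\cR$ be any equivalence relation of class $\rC^1$ on a manifold $X$. Put $A = \rL^\infty(X)$ and $M = \rL(\cR)$. Let $B \subset X$ be an invariant Borel set, $z = \mathbf 1_B$, and $\omega$ a nonprincipal ultrafilter on $\N$.
\begin{itemize}
\item[$\rm(i)$] If there is no invariant field on $T^*X$ over $B$, then $z(M' \cap A^\omega) = z \mathcal Z(M)$ and this algebra is atomic. In other words, $\cR|_B$ has at most countably many ergodic components and each is strongly ergodic.
\item[$\rm(ii)$] If there is no invariant field on $TX$ over $B$, then $z(M' \cap M^\omega) \subset A^\omega$.
\end{itemize}
In particular, if $\cR$ is ergodic and neither $TX$ nor $T^*X$ has an invariant field, then $\rL(\cR)$ is a full factor.
\end{letterthm}

An amenable relation always has invariant fields \cite[Section 4.3]{Zi84}, so the hypotheses are strong forms of nonamenability. Neither of them can be dropped from the last assertion (see Section \ref{remarks}).

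The proof of $\rm(i)$ uses the microlocal defect measures of Tartar \cite{Ta90} and G\'erard \cite{Ge91}. We need to know how they transform under a sequence of diffeomorphisms that converges only in the $\rC^1$ topology, and we prove this in Section \ref{defect}. The idea of passing from almost invariant vectors to invariant measures on a projective space of frequencies is classical for affine actions on tori and nilmanifolds \cite{Bu91, FS99, BG15}. The proof of $\rm(ii)$ starts, as in \cite{Ch82, Oz16, KTD20}, from the squared Fourier coefficients of a central sequence. The new step is to push them to the tangent bundle along secants.

For homogeneous spaces, the hypothesis of Theorem \ref{thmA} becomes a condition on the stabilizer. We obtain strongly ergodic actions of {\em all} dense subgroups, with no arithmetic input.

\begin{lettercor}\label{corB}
Let $G$ be a connected Lie group, $\Lambda < G$ any countable dense subgroup and $H < G$ a closed subgroup that preserves no probability measure on $\bP((\mathfrak g/\mathfrak h)^*)$. Then $\Lambda \curvearrowright G/H$ is strongly ergodic.

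In particular, let $n \geq 3$ and let $\Lambda < \PSL_n(\R)$ be any countable dense subgroup. Put
$$Y_\infty = (\R^n \setminus \{0\})/\{\pm 1\}, \qquad Y_\lambda = Y_\infty/ \lambda^{\Z/n} \quad (0 < \lambda < 1), \qquad Y_1 = \bP(\R^n).$$
Then $\rL^\infty(Y_\infty) \rtimes \Lambda$ is a full factor of type ${\rm II}_\infty$, and $\rL^\infty(Y_\lambda) \rtimes \Lambda$ is a full factor of type ${\rm III}_\lambda$ for every $0 < \lambda \leq 1$.
\end{lettercor}

For $G$ simple and $\Lambda$ with algebraic entries, strong ergodicity is due to \cite{BISG17} and holds for every $H$. Corollary \ref{corB} removes algebraicity at the price of a condition on $H$. This condition fails when $H$ is amenable. Thus we do not decide whether every dense subgroup of a simple Lie group acts strongly ergodically on the group itself or on its full flag manifold.

Our second main result says that spectral gap and fullness survive $\rC^1$ perturbations. The perturbations need not preserve any measure or satisfy any relation.

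\begin{letterthm}\label{thmC}
Let $X$ be a closed connected manifold with a smooth positive probability measure $\mu$. Let $g_1, g_2, \dots$ be $\mu$-preserving $\rC^1$ diffeomorphisms that generate a group acting ergodically and preserving no probability measure on $\bP(TX)$ or on $\bP(T^*X)$. Then there exist $k \in \N$, $\kappa > 0$ and neighborhoods $\mathcal U_j$ of $g_j$ in $\Diff^1(X)$ such that the following hold for all $h_1 \in \mathcal U_1, \dots, h_k \in \mathcal U_k$.
\begin{itemize}
\item[$\rm(i)$] For every $f \in \rL^2(X, \mu)$, we have $\|f - \int f \, \rd\mu\|_2 \leq \kappa \sum_{j = 1}^k \|f \circ h_j - f\|_2$.
\item[$\rm(ii)$] Every countable group $\Gamma < \Diff^1(X)$ containing $h_1, \dots, h_k$ acts strongly ergodically, and the factor of its orbit equivalence relation is full.
\end{itemize}
Such diffeomorphisms $g_j$ exist whenever $\dim X \geq 2$. In that case, there is a nonempty open subset of $\Diff^1(X)^{k+1}$ each of whose elements generates a strongly ergodic action with a full factor of type ${\rm III}$.
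\end{letterthm}

The closest earlier work is by DeWitt and Dolgopyat \cite{DD25}. They prove an essential spectral gap on Sobolev spaces of small index for random products of smooth volume preserving diffeomorphisms of a closed manifold that are coexpanding on average, and they show that it is stable. For smooth volume preserving perturbations, Theorem \ref{thmC}$\rm(i)$ is close to their result. Without an invariant volume, stably ergodic actions by $\rC^{1+\alpha}$ diffeomorphisms were constructed by Fakhari, Nassiri and Rajabzadeh \cite{FNR21}. Theorem \ref{thmC} gives a spectral gap inequality in that setting and needs only $\rC^1$ regularity.

Theorem \ref{thmA} requires no compactness, and its hypotheses ignore null sets. It therefore applies to singular moduli spaces. We use this to strengthen Goldman's ergodicity theorem \cite{Go97}.

\begin{lettercor}\label{corD}
Let $\Sigma$ be a closed orientable surface of genus at least two. The action of the mapping class group $\Mod(\Sigma)$ on $\mathrm{Hom}(\pi_1(\Sigma), \SU(2))/\SU(2)$, endowed with its symplectic volume, is strongly ergodic. The von Neumann algebra of its orbit equivalence relation is a full factor of type ${\rm II}_1$.
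\end{lettercor}

\tableofcontents

\section{Preliminaries}\label{preliminaries}

Manifolds are smooth, Hausdorff, second countable and without boundary. We fix a nonprincipal ultrafilter $\omega$ on $\N$. Limits in the index $n$ are taken along $\omega$.

\subsection*{Equivalence relations and von Neumann algebras}

Let $\cR$ be a nonsingular countable Borel equivalence relation on a standard probability space $(Y, \nu)$, with full group $[\cR]$. We use the following facts from \cite{FM77}. The relation $\cR$ is the orbit equivalence relation of a countable subgroup of $[\cR]$. The algebra $M = \rL(\cR)$ is generated by $A = \rL^\infty(Y)$ and unitaries $u_T$, $T \in [\cR]$, and its center $\mathcal Z(M)$ consists of the $\cR$-invariant functions.

Let $\rE_A : M \to A$ be the conditional expectation and put $\varphi = \nu \circ \rE_A$. Every $w \in M$ has a kernel $\widehat w : \cR \to \C$, whose restriction to the diagonal is $\rE_A(w)$. For $a \in A$ and $T \in [\cR]$,
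\begin{equation}\label{kernel}
\begin{gathered}
\sum_{y' \sim y} |\widehat w(y', y)|^2 = \rE_A(w^*w)(y), \qquad \widehat{u_T^* w u_T}(y', y) = \widehat w(Ty', Ty), \\
\widehat{(aw - wa)}(y', y) = (a(y') - a(y)) \, \widehat w(y', y).
\end{gathered}
\end{equation}
The integral of the first expression against $\nu$ is $\|w\|_\varphi^2 = \varphi(w^*w)$.

\subsection*{Ultraproducts, strong ergodicity and full factors}

We denote by $M^\omega$ the Ocneanu ultraproduct \cite{Oc85, AH14}. Its elements $w = (w_n)^\omega$ are represented by bounded sequences, it contains $M$ and $A^\omega$, and $\varphi^\omega(w) = \lim_n \varphi(w_n)$ is a faithful normal state. If $w \in M' \cap M^\omega$, then $\|x w_n - w_n x\|_\varphi \to 0$ for every $x \in M$.

An element $(f_n)^\omega \in A^\omega$ commutes with $M$ if and only if $f_n \circ T - f_n \to 0$ in measure for every $T \in [\cR]$. The relation $\cR$ is strongly ergodic if and only if $M' \cap A^\omega = \C 1$. The algebra $M$ is a full factor if and only if $M' \cap M^\omega = \C 1$ \cite[Theorem 5.2]{AH14}.

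\subsection*{Derivative cocycles}

Let $\cR$ be of class $\rC^1$ on $(X, \mu)$. It is nonsingular, because $\rC^1$ diffeomorphisms preserve null sets. Two $\rC^1$ maps that agree on a Borel set have the same derivative at the density points of that set. Hence, off an invariant null set, there is a Borel cocycle $D(x', x) : T_xX \to T_{x'}X$ on $\cR$ with the following property: if $h$ is a local $\rC^1$ diffeomorphism, then $D(h(x), x) = Dh(x)$ for almost every $x$ such that $h(x) \sim x$. The cocycle acts on $T^*X$ by the inverse transpose.

For a $\rC^1$ diffeomorphism $h$ between open subsets of $X$, we write $J_h$ for its Jacobian with respect to $\mu$, and $\widetilde h$ for the induced map on $\bP(T^*X)$:
$$\widetilde h(x, [\xi]) = \big(h(x), [(Dh(x)^{\mathsf T})^{-1} \xi]\big).$$
The total mass of an invariant field is an invariant function. So in the ergodic case, invariant fields can be normalized to consist of probability measures.

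\begin{lem}\label{lem-dense}
Let $G$ be a Lie group, $\Lambda < G$ a countable dense subgroup, $H < G$ a closed subgroup and $V$ a finite dimensional real representation of $H$. If $\Lambda$ preserves a nonzero field of finite measures on the projectivization of the bundle $G \times_H V \to G/H$, then $H$ preserves a probability measure on $\bP(V)$.
\end{lem}

\begin{proof}
A measurable function on $G$ that is invariant under left translation by $\Lambda$ is almost everywhere constant. Let $m$ be the field. The map $F(g) = g^{-1}_* m_{gH}$ takes values in the finite measures on $\bP(V)$ and is left $\Lambda$-invariant, so it is almost everywhere equal to a nonzero constant. This constant is $H$-invariant since $F(gh) = h^{-1}_* F(g)$ for $h \in H$.
\end{proof}

\subsection*{Transvections and twist maps}

We exclude invariant measures by a standard recurrence argument. A similar use of twist maps appears in \cite{CD22}.

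\begin{lem}\label{lem-twist}
\leavevmode
\begin{itemize}
\item[$\rm(i)$] Let $t(v) = v + \ell(v) w$ be a transvection of a finite dimensional real vector space $V$, where $\ell \neq 0$, $w \neq 0$ and $\ell(w) = 0$. Every finite $t$-invariant measure on $\bP(V)$ is carried by $\bP(\ker \ell)$.
\item[$\rm(ii)$] Let $(\Phi_s)$ be a smooth periodic flow on a manifold $U$, with generating vector field $\zeta$. Let $\theta : U \to \R$ be smooth and $\Phi$-invariant, and put $\tau(x) = \Phi_{\theta(x)}(x)$. Every finite $\tau$-invariant measure on $\bP(TU)$, respectively on $\bP(T^*U)$, vanishes on the open set
$$\{(x, [v]) \mid \rd\theta(v) \neq 0, \ \zeta(x) \neq 0\}, \quad \text{respectively} \quad \{(x, [\xi]) \mid \xi(\zeta) \neq 0, \ \rd\theta_x \neq 0\}.$$
\end{itemize}
\end{lem}

\begin{proof}
Suppose that a transformation preserves a finite measure and that $\beta$ is a positive measurable function, defined on an invariant set, that tends to $0$ along every forward orbit. Then this set is null, by dominated convergence applied to $\min(\beta, 1)$.

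For $\rm(i)$, take $\beta([v]) = |\ell(v)|/\|v\|$ and note that $t^k v = v + k \ell(v) w$.

For $\rm(ii)$, choose a $\Phi$-invariant Riemannian metric. We have $\tau^k(x) = \Phi_{k\theta(x)}(x)$ and $\rd\theta(\zeta) = 0$, so
$$D\tau^k(x) \, v = D\Phi_{k\theta(x)}(x) \big(v + k \, \rd\theta(v) \, \zeta(x)\big).$$
Thus $\tau$ preserves $\zeta$ and $\rd\theta$. The images of $v$ and $\xi$ under $\tau^k$ have norms $\|v + k \, \rd\theta(v) \zeta\|$ and $\|\xi - k \, \xi(\zeta) \, \rd\theta\|$, and these tend to infinity on the sets in question. Take $\beta = |\rd\theta(v)|/\|v\|$, respectively $\beta = |\xi(\zeta)|/\|\xi\|$.
\end{proof}

\section{Defect measures and $\rC^1$ changes of variables}\label{defect}

\subsection*{The symbol representation}

Let $\Omega \subset \R^d$ be open. Consider the bounded sequences $(f_n)$ in $\rL^2(\R^d)$ that converge weakly to $0$ and are supported in a common compact subset of $\Omega$. Denote by $\cH(\Omega)$ the Hilbert space obtained from them by separation and completion for the form $\lim_n \langle f_n, f'_n \rangle$. Finitely many terms of a sequence may be left undefined.

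For $\psi \in \rC(\bP(\R^d))$, let $\psi(\mathrm D)$ be the Fourier multiplier with symbol $\xi \mapsto \psi([\xi])$. We use one result from harmonic analysis, the first commutation lemma of \cite[Lemma 1.7]{Ta90}: {\em for every $a \in \rC_0(\R^d)$, the commutator $[a, \psi(\mathrm D)]$ is a compact operator on $\rL^2(\R^d)$.}

A compact operator sends bounded weakly null sequences to norm null sequences. Hence $\psi(\mathrm D) f_n - \chi \psi(\mathrm D) f_n \to 0$ whenever $\chi \in \rC_c(\Omega)$ equals $1$ on the supports of the $f_n$. It follows that $\rC(\bP(\R^d))$ acts on $\cH(\Omega)$ by Fourier multipliers, and that this action commutes with multiplication by $\rC_0(\Omega)$. We obtain a nondegenerate $\ast$-representation
$$\pi_\Omega : \rC_0(\bP(T^*\Omega)) = \rC_0(\Omega \times \bP(\R^d)) \to \mathbf B(\cH(\Omega)).$$
We extend it to bounded continuous functions, and to matrices of such functions acting on $\cH(\Omega)^d$.

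Let $e(x, [\xi]) = \xi \xi^{\mathsf T}/|\xi|^2$ be the orthogonal projection onto the line $[\xi]$. The next lemma describes the range of $\pi_\Omega(e)$ without the Fourier transform. By a {\em gradient sequence} in $\Omega$ we mean a vector $(\nabla v_n) \in \cH(\Omega)^d$, where the $v_n$ are bounded in the Sobolev space $\mathrm H^1(\R^d)$, are supported in a common compact subset of $\Omega$, and tend to $0$ in $\rL^2$.

\begin{lem}\label{lem-gradient}
The range of $\pi_\Omega(e)$ is the closure of the space of gradient sequences.
\end{lem}

\begin{proof}
Since $e(\mathrm D) \nabla v = \nabla v$, gradient sequences lie in the range. Conversely, let $\beta = (\beta_n)$ be a bounded weakly null sequence of $\C^d$-valued functions supported in a compact set $K \subset \Omega$. It suffices to show that $\pi_\Omega(e)\beta$ is a gradient sequence. Define $u_n$ by its Fourier transform,
$$\mathcal F u_n(\xi) = \mathbf 1_{\{|\xi| \geq 1\}} \, \frac{\xi \cdot \mathcal F\beta_n(\xi)}{{\rm i} |\xi|^2}.$$
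For each $r > 0$, the operator $\mathbf 1_{\{|\xi| \leq r\}} \mathcal F \, \mathbf 1_K$ is Hilbert--Schmidt, so $\mathbf 1_{\{|\xi| \leq r\}} \mathcal F \beta_n \to 0$ in $\rL^2$. This gives $\nabla u_n - e(\mathrm D) \beta_n \to 0$. It also gives $\lim_n \|u_n\|_2 \leq r^{-1} \sup_n \|\beta_n\|_2$ for all $r$, so $u_n \to 0$. Choose $\chi \in \rC_c^\infty(\Omega)$ equal to $1$ on $K$. Then $(\nabla(\chi u_n))$ is a gradient sequence, and it equals $(\chi \, e(\mathrm D)\beta_n) = \pi_\Omega(e) \beta$.
\end{proof}

\subsection*{Changes of variables}

Let $h : U \to U'$ and $h_n$ be $\rC^1$ diffeomorphisms between open subsets of $\R^d$, or of a manifold. We write $h_n \to h$ if $h_n$ is eventually defined on each compact subset of $U$ and converges to $h$ there in the $\rC^1$ sense, and the same holds for $h_n^{-1}$ and $h^{-1}$ on $U'$. Constant sequences are allowed.

Suppose that $h_n \to h$, where $h : \Omega \to \Omega'$ is a diffeomorphism between open subsets of $\R^d$. The formula
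$$W(f_n) = \big(|\det Dh_n|^{1/2} \, f_n \circ h_n\big)$$
defines a unitary $W : \cH(\Omega') \to \cH(\Omega)$. Indeed, norms are preserved and supports stay in a compact set. Weak convergence to $0$ is preserved because $|\det Dh_n^{-1}|^{1/2} \, a \circ h_n^{-1}$ converges uniformly on compact subsets of $\Omega'$ for every $a \in \rC_c(\Omega)$. The inverse of $W$ is defined in the same way from $h_n^{-1}$.

\begin{lem}\label{lem-change}
For every $b \in \rC_0(\bP(T^*\Omega'))$, we have $W \pi_{\Omega'}(b) W^* = \pi_\Omega(b \circ \widetilde h)$.
\end{lem}

\begin{proof}
Define a representation of $\rC_0(\bP(T^*\Omega))$ on $\cH(\Omega)$ by $\sigma(b) = W \pi_{\Omega'}(b \circ \widetilde h^{-1}) W^*$. We must show that $\sigma = \pi_\Omega$. The two representations agree on $\rC_0(\Omega)$, since $h_n \to h$ locally uniformly. The entries of $e$ separate the points of $\bP(\R^d)$. By the Stone--Weierstrass theorem, it suffices to prove that $\sigma(e) = \pi_\Omega(e)$.

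Let $\alpha = (\nabla v_n)$ be a gradient sequence in $\Omega$. Then $\alpha' = (\nabla(v_n \circ h_n^{-1}))$ is a gradient sequence in $\Omega'$. By the chain rule and the local uniform convergence of $Dh_n$, we have
$$\alpha = L \, W\alpha', \qquad L(x) = \chi(x) \, |\det Dh(x)|^{-1/2} \, Dh(x)^{\mathsf T},$$
for a suitable cutoff function $\chi \in \rC_c(\Omega)$. Lemma \ref{lem-gradient} gives $\pi_{\Omega'}(e)\alpha' = \alpha'$, that is, $\sigma(e \circ \widetilde h) W\alpha' = W\alpha'$. Now $(e \circ \widetilde h)(x, [\xi])$ is the projection onto the line $[(Dh(x)^{\mathsf T})^{-1}\xi]$, and $L(x)$ maps this line into $[\xi]$. So $e \, L \, (e \circ \widetilde h) = L \, (e \circ \widetilde h)$, and therefore
$$\sigma(e) \alpha = \sigma\big(e \, L \, (e \circ \widetilde h)\big) W\alpha' = \sigma\big(L \, (e \circ \widetilde h)\big) W\alpha' = \alpha.$$
By Lemma \ref{lem-gradient} again, $\pi_\Omega(e) \leq \sigma(e)$.

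The difference $\sigma(e) - \pi_\Omega(e)$ is thus a positive $d \times d$ matrix of operators. Its diagonal entries add up to $0$, because those of $e$ add up to $1$. Hence the difference is zero.
\end{proof}

\subsection*{Defect measures on manifolds}

Let $(X, \mu)$ be a manifold with a smooth positive density. We call $f = (f_n)$ an {\em oscillating sequence} if it is bounded and weakly null in $\rL^2(K, \mu)$ for every compact $K \subset X$.

\begin{prop}\label{prop-defect}
To every oscillating sequence $f$ one can associate a positive Radon measure $m_f$ on $\bP(T^*X)$, compatibly with restriction to open subsets, so that the following hold.
\begin{itemize}
\item[$\rm(i)$] The projection of $m_f$ to $X$ is the vague limit of $|f_n|^2 \mu$.
\item[$\rm(ii)$] We have $m_{af} = |a|^2 m_f$ for every continuous function $a$ on $X$.
\item[$\rm(iii)$] For every $b \in \rC_c(\bP(T^*X))$, there are a compact set $K \subset X$ and a constant $c$ such that, for all oscillating sequences $f$ and $f'$,
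$$|m_f(b) - m_{f'}(b)| \leq c \lim_n \|f_n - f_n'\|_{\rL^2(K)} \big(\|f_n\|_{\rL^2(K)} + \|f'_n\|_{\rL^2(K)}\big).$$
\item[$\rm(iv)$] If $h_n \to h$, where $h : U \to U'$, then $J_h \cdot m_{(f_n \circ h_n)} = (\widetilde h^{-1})_* m_f$ over $U$.
\end{itemize}
\end{prop}

\begin{proof}
Identify a chart domain with an open set $\Omega \subset \R^d$, and write $\mu = \rho \, \rd x$ there. For $b \in \rC_c(\bP(T^*\Omega))$, choose $\chi \in \rC_c(\Omega)$ equal to $1$ on the projection of the support of $b$, and put
$$m_f(b) = \langle \pi_\Omega(b) \eta, \eta \rangle, \qquad \eta = (\rho^{1/2} \chi f_n) \in \cH(\Omega).$$
This is a positive functional that does not depend on $\chi$. By Lemma \ref{lem-change}, applied to a change of charts, it does not depend on the chart either. The local measures therefore glue to a Radon measure $m_f$.

Properties $\rm(i)$, $\rm(ii)$ and $\rm(iii)$ are immediate in a chart, and follow in general by a partition of unity. Property $\rm(iv)$ is also local. In charts, $W$ sends the vector attached to $f$ to the vector attached to $(J_h^{1/2} f_n \circ h_n)$, up to the choice of the cutoff. So $\rm(iv)$ follows from Lemma \ref{lem-change} and $\rm(ii)$.
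\end{proof}

\section{Proofs of Theorem \ref{thmA} and Corollary \ref{corB}}

The two parts of Theorem \ref{thmA} have independent proofs. We begin with almost invariant functions.

\begin{proof}[Proof of Theorem \ref{thmA}$\rm(i)$]
Let $f = (f_n)^\omega \in M' \cap A^\omega$. The weak$^*$ limit of $(f_n)$ is an invariant function, so it lies in $\mathcal Z(M)$. After subtracting it and rescaling, we may assume that $f_n \to 0$ weakly and $|f_n| \leq 1$. We must show that $zf = 0$.

By Proposition \ref{prop-defect}$\rm(i)$, the projection of $m_f$ to $X$ is at most $\mu$. We may therefore disintegrate $m_f = \int_X m_x \, \rd\mu(x)$, where $m_x$ is a measure on $\bP(T_x^*X)$ of mass at most $1$. The mass of $m_x$, as a function of $x$, is the weak$^*$ limit of $|f_n|^2$.

For every Borel set $C \subset X$, we have
\begin{equation}\label{locality}
m_{\mathbf 1_C f} = \mathbf 1_C \, m_f.
\end{equation}
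Indeed, choose continuous functions $0 \leq a_k \leq 1$ converging to $\mathbf 1_C$ in $\rL^2(\mu)$. Since $|f_n| \leq 1$, Proposition \ref{prop-defect}$\rm(iii)$ gives $m_{a_k f} \to m_{\mathbf 1_C f}$ vaguely. On the other hand, $m_{a_k f} = a_k^2 m_f \to \mathbf 1_C m_f$ because $m_f$ projects below $\mu$. The same argument applies to any uniformly bounded oscillating sequence on an open subset of $X$.

Let $h : U \to U'$ be a $\rC^1$ diffeomorphism and $C \subset U$ a Borel set such that the graph of $h|_C$ is contained in $\cR$. The set $C$ is a countable union of Borel sets on each of which $h$ agrees with an element of $[\cR]$. Hence $\mathbf 1_C(f_n \circ h - f_n) \to 0$ in $\rL^2(\mu)$. By \eqref{locality} and Proposition \ref{prop-defect}$\rm(iii)$, we get $\mathbf 1_C \, m_{f \circ h} = \mathbf 1_C \, m_f$.

By Proposition \ref{prop-defect}$\rm(iv)$ and the change of variables formula,
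$$m_{f \circ h} = \int_U (Dh(x)^{\mathsf T})_* m_{h(x)} \, \rd\mu(x).$$
Therefore $m_x = (Dh(x)^{\mathsf T})_* m_{h(x)}$ for almost every $x \in C$. Countably many such graphs cover $\cR$, so the family $(m_x)$ is invariant. By hypothesis, $m_x = 0$ for almost every $x \in B$. This means that $\lim_n \int_B |f_n|^2 \, \rd\mu = 0$, that is, $zf = 0$. We have proved that $z(M' \cap A^\omega) = z\mathcal Z(M)$.

Suppose that $z \mathcal Z(M)$ had a nonzero diffuse direct summand. This summand would contain a weakly null sequence $(r_n)$ of unitaries. Then $(r_n)^\omega$ would be a nonzero element of $z(M' \cap A^\omega)$ with weak limit $0$, which we have just excluded. So $z\mathcal Z(M)$ is atomic.
\end{proof}

We prove Theorem \ref{thmA}$\rm(ii)$ in a more general form, in which only a quotient of the relation is differentiable.

\begin{df}
Let $\cR$ be a nonsingular equivalence relation on $(Y, \nu)$. A {\em differentiable model} for $\cR$ consists of a manifold $X$, a Borel map $p : Y \to X$ that is injective on every $\cR$-class, and a Borel cocycle $D(y', y) : T_{p(y)}X \to T_{p(y')}X$. We require that $\cR$ be a countable union of graphs of Borel maps $\phi$, for each of which there is a local $\rC^1$ diffeomorphism $h$ of $X$ with $p(\phi(y)) = h(p(y))$ and $D(\phi(y), y) = Dh(p(y))$.
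\end{df}

Off a null set, a relation of class $\rC^1$ is a differentiable model for itself, with $p = \mathrm{id}$. Invariant fields on $p^*TX$ are defined as before, using the cocycle $D$.

\begin{thm}\label{thm-secant}
Let $(X, p, D)$ be a differentiable model for $\cR$. Put $A = \rL^\infty(Y)$ and $M = \rL(\cR)$. Let $B \subset Y$ be an invariant Borel set over which $p^*TX$ has no invariant field. Then $\mathbf 1_B (M' \cap M^\omega) \subset A^\omega$.
\end{thm}

\begin{proof}
Let $w = (w_n)^\omega \in M' \cap M^\omega$ with $\|w_n\| \leq 1$. Put $q_n(y', y) = |\widehat w_n(y', y)|^2$ for $y' \neq y$, and $q_n(y, y) = 0$. Define a measure on $\cR$ by
$$\lambda_n(F) = \int_Y \sum_{y' \sim y} \mathbf 1_F(y', y) \, q_n(y', y) \, \rd\nu(y).$$
By \eqref{kernel}, we have $\sum_{y'} q_n(y', y) \leq 1$. The same formulas and the Cauchy--Schwarz inequality give, for $T \in [\cR]$,
\begin{equation}\label{almost-inv}
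\int_Y \sum_{y' \sim y} |q_n(Ty', Ty) - q_n(y', y)| \, \rd\nu(y) \leq 2 \|u_T^* w_n u_T - w_n\|_\varphi \to 0.
\end{equation}
Fix a compatible metric on $X$.

\begin{claim}
For every countable Borel partition of $Y$, the $\lambda_n$-measure of the set of pairs $(y', y)$ lying in two different pieces tends to $0$. For every measurable function $r : Y \to (0, \infty)$, the $\lambda_n$-measure of $\{\dist(p(y'), p(y)) \geq r(y)\}$ tends to $0$.
\end{claim}

\begin{proof}[Proof of the Claim]
For a piece $C$, the measure of $\{y \in C, \ y' \notin C\}$ is at most $\|\mathbf 1_C w_n - w_n \mathbf 1_C\|_\varphi^2$, which tends to $0$. It is also at most $\nu(C)$, uniformly in $n$. Summing over the pieces gives the first assertion.

For the second, let $\varepsilon > 0$ and choose $r_0 > 0$ with $\nu(\{r < r_0\}) < \varepsilon$. Partition $X$ into countably many Borel sets of diameter less than $r_0$, and apply the first assertion to their preimages. The limit in question is then at most $\varepsilon$.
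\end{proof}

Using a countable atlas, choose in a Borel way a chart $c_x$ around each point $x \in X$. For $x' \neq x$ in the domain of $c_x$, let
$$\dir(x, x') = \big[Dc_x(x)^{-1}(c_x(x') - c_x(x))\big] \in \bP(T_xX)$$
be the direction of the secant from $x$ to $x'$. Extend $\dir$ in a Borel way to all pairs of distinct points. If $h$ is a $\rC^1$ diffeomorphism defined near $x$, then differentiability at $x$ gives
\begin{equation}\label{secant}
\dist\big(\dir(h(x), h(x')), \ Dh(x) \dir(x, x')\big) \to 0 \quad \text{as } x' \to x,
\end{equation}
for any compatible metric on $\bP(T_{h(x)}X)$.

Since $p$ is injective on classes, we may define
$$m_{n, y} = \sum_{y' \sim y, \ y' \neq y} q_n(y', y) \, \delta_{\dir(p(y), p(y'))}.$$
After a Borel trivialization of $TX$, the fields $m_n$ lie in the unit ball of the dual of $\rL^1(Y, \rC(\bP(\R^d)))$, where $d = \dim X$. Let $(m_y)$ be their weak$^*$ limit. We show that it is invariant.

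Fix $T \in [\cR]$ and a measurable map $y \mapsto \psi_y \in \rC(\bP(\R^d))$ with $\|\psi_y\|_\infty \leq 1$. By \eqref{almost-inv},
$$\int_Y m_{n, Ty}(\psi_y) \, \rd\nu(y) - \int_{\cR} \psi_y\big(\dir(p(Ty), p(Ty'))\big) \, \rd\lambda_n(y', y) \to 0.$$
Partition $Y$ into countably many Borel pieces such that, on each of them, $p \circ T = h \circ p$ and $D(Ty, y) = Dh(p(y))$ for a single local diffeomorphism $h$. Let $\varepsilon > 0$. By \eqref{secant}, there is a measurable function $r > 0$ such that
$$\big|\psi_y\big(\dir(p(Ty), p(Ty'))\big) - \psi_y\big(D(Ty, y) \dir(p(y), p(y'))\big)\big| \leq \varepsilon$$
whenever $y$ and $y'$ lie in the same piece and $0 < \dist(p(y'), p(y)) < r(y)$. By the Claim, the remaining pairs have $\lambda_n$-measure tending to $0$. As $\varepsilon$ is arbitrary,
$$\int_Y m_{n, Ty}(\psi_y) \, \rd\nu(y) - \int_Y m_{n, y}\big(\psi_y \circ D(Ty, y)\big) \, \rd\nu(y) \to 0.$$
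Both integrals are weak$^*$ continuous functionals of the field, the first one because $T$ is nonsingular. Passing to the limit, we obtain $m_{Ty} = D(Ty, y)_* m_y$ almost everywhere. This holds for all $T$ in a countable group generating $\cR$, so $(m_y)$ is invariant.

By hypothesis, $m_y = 0$ for almost every $y \in B$. Hence
$$\lim_n \|(w_n - \rE_A(w_n)) \mathbf 1_B\|_\varphi^2 = \lim_n \int_B m_{n, y}(1) \, \rd\nu(y) = 0.$$
Since $\varphi^\omega$ is faithful and $\mathbf 1_B$ is central, $\mathbf 1_B w = (\mathbf 1_B \rE_A(w_n))^\omega \in A^\omega$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thmA}]
Part $\rm(ii)$ is Theorem \ref{thm-secant} with $p = \mathrm{id}$. If both hypotheses hold with $B = X$, then $M' \cap M^\omega = M' \cap A^\omega = \mathcal Z(M)$, and this algebra is trivial when $\cR$ is ergodic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
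The action $\Lambda \curvearrowright G/H$ is ergodic because $\Lambda$ is dense. Its cotangent bundle is $G \times_H (\mathfrak g/\mathfrak h)^*$, which has no invariant field by Lemma \ref{lem-dense}. By Theorem \ref{thmA}$\rm(i)$, the action is strongly ergodic.

Now let $G = \PSL_n(\R)$ with $n \geq 3$, and fix $v \in \R^n \setminus \{0\}$. The group $G$ acts transitively on $Y_\infty$. The stabilizer of $\pm v$ contains all the transvections
$$t_{\ell, w}(x) = x + \ell(x) w, \qquad \ell(v) = \ell(w) = 0.$$
On the cotangent space $(\R^n)^*$, the element $t_{\ell, w}$ acts by $\xi \mapsto \xi - \xi(w)\ell$. Since $n \geq 3$, every $w \neq 0$ admits such an $\ell \neq 0$. By Lemma \ref{lem-twist}$\rm(i)$, an invariant probability measure on $\bP((\R^n)^*)$ would be carried by $\{\xi(w) = 0\}$ for every $w$ in a basis, which is impossible. So $\Lambda \curvearrowright Y_\infty$ is strongly ergodic, and so are its quotients $\Lambda \curvearrowright Y_\lambda$ for $0 < \lambda \leq 1$.

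Let $Y$ be any of these spaces and $p : Y \to \bP(\R^n)$ the natural map. A nontrivial projective transformation has a null set of fixed points. Thus $\Lambda \curvearrowright Y$ is essentially free and, off an invariant null set, $p$ is a differentiable model for its orbit equivalence relation.

The fiber of $p^*T\bP(\R^n)$ at the class of $v$ is $\R^n/\R v$, on which $t_{\ell, w}$ acts by $x \mapsto x + \ell(x) w$. Every nonzero linear form $\ell$ on this quotient vanishes at some nonzero $w$, because the quotient has dimension at least two. By Lemma \ref{lem-twist}$\rm(i)$, the stabilizer preserves no probability measure on $\bP(\R^n/\R v)$. Lemma \ref{lem-dense} and Theorem \ref{thm-secant} now show that $M = \rL^\infty(Y) \rtimes \Lambda$ satisfies $M' \cap M^\omega \subset A^\omega$. By strong ergodicity, $M$ is full.

It remains to identify the types. The action on $Y_\infty$ is ergodic and preserves an infinite nonatomic measure, so it is of type ${\rm II}_\infty$. The homothety of ratio $s$ multiplies this measure by $s^n$. Hence the Maharam extension of $Y_1$ is $Y_\infty$, which is ergodic, and $Y_1$ is of type ${\rm III}_1$.

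For $0 < \lambda < 1$, the Maharam extension of $Y_\lambda$ is $(Y_\infty \times \R)/\Z$, where the generator of $\Z$ acts by the homothety of ratio $\lambda^{1/n}$ and by a translation of length $|\log \lambda|$. By ergodicity of $Y_\infty$, its $\Lambda$-invariant functions are the functions on $\R/(\log \lambda)\Z$. So the associated flow is periodic with period $|\log \lambda|$, and $Y_\lambda$ is of type ${\rm III}_\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thmC}}

Fix a metric on $\Diff^1(X)$ that induces the $\rC^1$ topology. Since $X$ is compact, convergence $h_n \to h$ in this topology is convergence in the sense of Section \ref{defect}.

\begin{proof}[Proof of $\rm(i)$]
Suppose that no choice of $k$, $\kappa$ and neighborhoods works. Then for every $n$ there are diffeomorphisms $h_{n, 1}, \dots, h_{n, n}$, with $h_{n, j}$ at distance less than $1/n$ from $g_j$, and a function $f_n \in \rL^2(X, \mu)$ such that
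$$\|f_n\|_2 = 1, \qquad \int_X f_n \, \rd\mu = 0, \qquad \|f_n \circ h_{n, j} - f_n\|_2 \leq \frac1n \quad (j \leq n).$$
Let $f_\infty$ be the weak limit of $(f_n)$. For $a \in \rC(X)$, we have
$$\langle f_n \circ h_{n, j}, a \rangle = \langle f_n, J_{h_{n, j}^{-1}} \cdot a \circ h_{n, j}^{-1} \rangle \to \langle f_\infty, a \circ g_j^{-1} \rangle = \langle f_\infty \circ g_j, a \rangle.$$
So $f_\infty$ is invariant under every $g_j$. By ergodicity it is constant, and hence zero.

Thus $f = (f_n)$ is an oscillating sequence. As $X$ is compact, $m_f$ is a probability measure on $\bP(T^*X)$. By Proposition \ref{prop-defect}$\rm(iii)$ and $\rm(iv)$, and since $J_{g_j} = 1$, we have
$$m_f = m_{(f_n \circ h_{n, j})} = (\widetilde g_j^{-1})_* m_f \quad \text{for every } j.$$
This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of $\rm(ii)$]
Part $\rm(i)$ remains true when $k$ is increased and the neighborhoods are made smaller. We claim that after doing so, no admissible tuple $(h_1, \dots, h_k)$ preserves a field on $TX$.

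Otherwise, we find $h_{n, j} \to g_j$ as above such that $h_{n, 1}, \dots, h_{n, n}$ preserve a field $(m_{n, x})_{x \in X}$. For large $n$ these diffeomorphisms act ergodically by $\rm(i)$, so we may assume that each $m_{n, x}$ is a probability measure. Put $m_n = \int_X m_{n, x} \, \rd\mu(x)$, a probability measure on $\bP(TX)$. Its image under $Dh_{n, j}$ is $J_{h_{n, j}^{-1}} \cdot m_n$, and $J_{h_{n, j}^{-1}} \to 1$ uniformly. The weak$^*$ limit of $(m_n)$ is then a probability measure on $\bP(TX)$ invariant under every $g_j$. This contradicts the hypothesis and proves the claim.

Let $\Gamma$ be a countable group containing $h_1, \dots, h_k$, and let $M$ be the von Neumann algebra of its orbit equivalence relation. Applying $\rm(i)$ to representing sequences gives $M' \cap A^\omega = \C 1$. The claim and Theorem \ref{thmA}$\rm(ii)$ give $M' \cap M^\omega \subset A^\omega$. Hence $M$ is a full factor.
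\end{proof}

\begin{proof}[Proof of the last assertions]
Assume that $d = \dim X \geq 2$. Let $\mathcal G$ be the group of smooth $\mu$-preserving diffeomorphisms of $X$, and let $(g_j)$ be a $\rC^1$-dense sequence in $\mathcal G$. By continuity, a function in $\rL^2(X)$, or a measure on $\bP(TX)$ or $\bP(T^*X)$, that is invariant under all the $g_j$ is invariant under $\mathcal G$. So it suffices to check the hypotheses for $\mathcal G$. Around each point we use a chart in which $\mu$ is Lebesgue measure. Such a chart is obtained by integrating the density along one coordinate.

Let $\chi$ be a smooth cutoff function in the chart and let $i \neq j$. The vector field $\partial_j(\chi x_j) \, \partial_i - \partial_i(\chi x_j) \, \partial_j$ is divergence free and compactly supported, and it equals $\partial_i$ on the interior of $\{\chi = 1\}$. Thus a $\mathcal G$-invariant function is locally invariant under small translations. Since $X$ is connected, it is constant.

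Next, fix a point $x$ in the chart and orthonormal vectors $e_1, e_2 \in \R^d$. For small $r > 0$, let $U$ be the ball of radius $2r$ centered at $x_0 = x - re_1$. Let $\Phi$ be the flow of rotations about $x_0$ in the plane spanned by $e_1$ and $e_2$. Choose $\theta \in \rC_c^\infty(U)$ radial about $x_0$, with $\rd\theta_x \neq 0$. The twist map $\tau$ of Lemma \ref{lem-twist}$\rm(ii)$ has Jacobian $1$ and extends by the identity to an element of $\mathcal G$. Here $\zeta(x) = re_2$, and $\rd\theta_x$ is a nonzero multiple of $\langle \, \cdot \, , e_1 \rangle$.

Given a nonzero tangent vector $v$ at $x$, we may take $e_1 = v/|v|$. Given a nonzero covector $\xi$ at $x$, we may take $e_2$ with $\xi(e_2) \neq 0$. By Lemma \ref{lem-twist}$\rm(ii)$, a finite $\mathcal G$-invariant measure on $\bP(TX)$ or on $\bP(T^*X)$ vanishes near every point, so it is zero. This proves that suitable $g_j$ exist.Finally, fix a smooth diffeomorphism $g_0$ that does not preserve $\mu$. Its Jacobian is continuous, nonconstant and of integral $1$. As $X$ is connected, $\delta := \|J_{g_0}^{-{\rm i}} - 1\|_2$ is positive. Let $(h_0, \dots, h_k)$ be close to $(g_0, \dots, g_k)$. By $\rm(ii)$, the group it generates acts strongly ergodically and has a full factor.

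Suppose that this factor is semifinite. Then the group preserves a $\sigma$-finite measure $\rho\mu$ equivalent to $\mu$. The unimodular function $f = \rho^{\rm i}$ satisfies $f \circ h = J_h^{-{\rm i}} f$ for every $h$ in the group. By $\rm(i)$, the distance from $f$ to the constants is at most $\kappa \sum_{j = 1}^k \|J_{h_j}^{-{\rm i}} - 1\|_2$. Therefore
$$\|J_{h_0}^{-{\rm i}} - 1\|_2 = \|f \circ h_0 - f\|_2 \leq \big(1 + \|J_{h_0}^{-1}\|_\infty^{1/2}\big) \, \kappa \sum_{j = 1}^k \|J_{h_j}^{-{\rm i}} - 1\|_2.$$
As $(h_0, \dots, h_k)$ tends to $(g_0, \dots, g_k)$, the left-hand side tends to $\delta$ and the right-hand side tends to $0$. So the factor is of type ${\rm III}$ for all tuples in a neighborhood of $(g_0, \dots, g_k)$.
\end{proof}

\section{Mapping class group actions on character varieties}

Let $\Sigma$ be a closed orientable surface of genus at least two, and let $X$ be the space of conjugacy classes of irreducible representations $\rho : \pi_1(\Sigma) \to \SU(2)$. For a nontrivial simple closed curve $\alpha$, put
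$$U_\alpha = \{[\rho] \in X \mid \rho(\alpha) \neq \pm 1\}, \qquad \theta_\alpha([\rho]) = \arccos\big(\tfrac12 \tr \rho(\alpha)\big).$$
We use the following results of Goldman \cite{Go86, Go97} and of Goldman and Xia \cite{GX11}.
\begin{itemize}
\item[$\rm(a)$] The space $X$ is a symplectic manifold of finite volume and is conull in the character variety. The group $\Mod(\Sigma)$ acts on $X$ by symplectic diffeomorphisms, and this action is ergodic.
\item[$\rm(b)$] The Hamiltonian flow $\Phi^\alpha$ of $\theta_\alpha$ is periodic on $U_\alpha$. The Dehn twist along $\alpha$ acts on $U_\alpha$ by $x \mapsto \Phi^\alpha_{c \theta_\alpha(x)}(x)$, where $c \neq 0$ is a constant depending on normalizations.
\item[$\rm(c)$] At almost every point of $X$, the differentials of the functions $[\rho] \mapsto \tr \rho(\alpha)$, for $\alpha$ simple, span the cotangent space.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{corD}]
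Let $\mu$ be the normalized symplectic volume. Suppose that $(m_x)$ is an invariant field on $T^*X$. By ergodicity, we may assume that each $m_x$ is a probability measure. Then $m = \int_X m_x \, \rd\mu(x)$ is a $\Mod(\Sigma)$-invariant probability measure on $\bP(T^*X)$.

Let $\zeta_\alpha$ be the Hamiltonian vector field of $\theta_\alpha$ on $U_\alpha$. It vanishes exactly where $\rd\theta_\alpha$ does. By $\rm(b)$ and Lemma \ref{lem-twist}$\rm(ii)$, the set
$$\{(x, [\xi]) \mid x \in U_\alpha, \ \xi(\zeta_\alpha(x)) \neq 0\}$$
is $m$-null. There are countably many isotopy classes of curves. So for $m$-almost every $(x, [\xi])$, the covector $\xi$ annihilates $\zeta_\alpha(x)$ for all $\alpha$ with $x \in U_\alpha$.

Outside $U_\alpha$, the function $\tr \rho(\alpha)$ is extremal and its differential vanishes. Thus $\rm(c)$ says that the vectors $\zeta_\alpha(x)$, for $\alpha$ such that $x \in U_\alpha$, span $T_xX$ for $\mu$-almost every $x$. Since $m$ projects to $\mu$, this is a contradiction.

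Hence $T^*X$ has no invariant field. Neither does $TX$, because the symplectic form identifies the two bundles equivariantly. By Theorem \ref{thmA}, the action is strongly ergodic and its factor is full. The factor is of type ${\rm II}_1$ since $\mu$ is a nonatomic invariant probability measure.
\end{proof}

\section{Further remarks}\label{remarks}

We conclude by showing that the two hypotheses of Theorem \ref{thmA} are independent, and that both are needed for fullness.

\begin{prop}
There are ergodic smooth actions with each of the following behaviors.
\begin{itemize}
\item[$\rm(i)$] The cotangent bundle has no invariant field, but the factor is not full.
\item[$\rm(ii)$] The tangent bundle has no invariant field, but the action is not strongly ergodic.
\end{itemize}
\end{prop}

\begin{proof}
$\rm(i)$ Keep the notation of Corollary \ref{corB}, and let $\Lambda \times \Q_+^*$ act on $Y_\infty$, the second factor acting by homotheties. We have seen that $\Lambda$ alone preserves no field on $T^*Y_\infty$. Let $s_n \neq 1$ be positive rationals tending to $1$. The corresponding homotheties commute with the group, tend to the identity and have no fixed points. Their unitaries form a nontrivial central sequence.

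$\rm(ii)$ Let $d \geq 2$ and consider the maps of $\R^d \times \R$ given by
$$(x, t) \mapsto (ax + tb + c, \ t + s), \qquad a \in \SL_d(\Q), \quad b, c \in \Q^d, \quad s \in \Q.$$
They form a dense subgroup of a Lie group that acts transitively. The stabilizer of the origin acts on the tangent space by $(v, u) \mapsto (av + ub, u)$, with $a \in \SL_d(\R)$ and $b \in \R^d$. By Lemma \ref{lem-twist}$\rm(i)$, an invariant probability measure on $\bP(\R^{d+1})$ would be carried by $\{u = 0\}$, where the transvections of $\SL_d(\R)$ preserve none. By Lemma \ref{lem-dense}, the tangent bundle has no invariant field. However, the action has the translation action $\Q \curvearrowright \R$ as a quotient. This quotient is amenable and nonatomic, so it is not strongly ergodic.
\end{proof}

\end{document}
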